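\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\Rn{\mathbb{R}^n}
\newcommand\Om{\Omega}
\newcommand\lb{\lambda}
\newcommand\eps{\varepsilon}
\newcommand\F{\mathcal{F}}
\newcommand\D{\mathcal{D}}
\newcommand\J{\mathcal{J}}
\newcommand\Nn{\mathcal{N}}
\newcommand\HS{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[P\'olya's conjecture in high dimension]{P\'olya's conjecture for the Dirichlet spectrum is asymptotically true in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
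Consider the Dirichlet Laplacian on an arbitrary open set $\Om\subset\Rn$ of finite measure. This paper is about the following question:
\begin{center}
\textit{By what factor can the eigenvalue counting function exceed Weyl's law?}
\end{center}
P\'olya conjectured that it never does. The Berezin--Li--Yau inequality allows a factor which tends to $e$ as $n\to\infty$. We prove that the factor is at most $1+C\exp(-cn^{1/8})$, with absolute constants, for every set and at every energy. Our estimate also contains a negative boundary term. As a consequence, in high dimension, P\'olya's inequality holds with no loss at all for the first $\exp(cn^{9/8})$ eigenvalues of every open set. The proof relies on a sum rule for the heat operator compressed to $\Om$, and on a monotone perturbation supported mainly near the boundary, which controls very small spectral windows.
\end{abstract}

\maketitle

\section{Introduction}

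\subsection{Presentation of the problem}
Let $n\ge2$, let $B$ be the unit ball of $\Rn$ and $\omega_n=|B|$. For a nonempty open set $\Om\subset\Rn$ of finite measure, we denote by $\lb_1(\Om)\le\lb_2(\Om)\le\dots$ its Dirichlet eigenvalues, and we put
\[
N_\Om(\lb)=\#\{k:\lb_k(\Om)\le\lb\},\qquad W(\lb)=\frac{\omega_n}{(2\pi)^n}\lb^{n/2},\qquad \Lambda_k(\Om)=4\pi^2\Big(\frac{k}{\omega_n|\Om|}\Big)^{2/n}.
\]
Thus $W(\Lambda_k(\Om))|\Om|=k$, and Weyl's law says that $\lb_k(\Om)\sim\Lambda_k(\Om)$ as $k\to\infty$.

Bucur, Lamboley, Nahon and Prunier \cite{BLNP} showed that one scalar quantity, the Faber--Krahn or the Saint-Venant deficit, controls every eigenvalue of a set with $|\Om|=|B|$. For instance,
\[
|\lb_k(\Om)-\lb_k(B)|\le C_nk^{2+\frac4n}\lb_1(\Om)^{\frac12}\big(\lb_1(\Om)-\lb_1(B)\big)^{\frac12}.
\]
The power of the deficit is sharp. However, once $\Om$ is fixed, such estimates give no lower bound for large $k$. How low $\lb_k(\Om)$ can be, uniformly in $k$ and $\Om$, is the object of P\'olya's conjecture \cite{P61}:
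\begin{equation}\label{eq:polya}
N_\Om(\lb)\le W(\lb)|\Om|\quad\text{for all }\lb>0,\qquad\text{that is,}\qquad\lb_k(\Om)\ge\Lambda_k(\Om)\quad\text{for all }k.
\end{equation}
By \cite{CE14}, it holds for all sets if and only if the ball minimizes $\lb_k$ at fixed volume to leading order as $k\to\infty$.

Inequality \eqref{eq:polya} is known for tiling domains \cite{P61}, for some products \cite{L97} and for balls \cite{FLPS23}. It was recently announced for simply connected planar domains \cite{planar}. For general sets, the basic estimate is that of Berezin \cite{B72} and Li and Yau \cite{LY83}, which gives
\begin{equation}\label{eq:LY}
N_\Om(\lb)\le\Big(1+\frac2n\Big)^{n/2}W(\lb)|\Om|\le e\,W(\lb)|\Om|.
\end{equation}
The underlying bound on eigenvalue sums has been refined by lower order terms \cite{M03,FLP25}, and extended to some Riesz exponents below one for convex sets \cite{FL24}. Wang and Xie \cite{WX1,WX2,WX3} improved the coefficient in the bound for individual eigenvalues. Jiang and Lin \cite{JL} obtained a factor $1+\eps$ on Lipschitz domains, above an explicit energy which depends on the domain. Finally, Freitas \cite{F19} observed that the Faber--Krahn inequality alone implies \eqref{eq:polya} for a number of eigenvalues which is exponential in $n$.

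We are not aware of an earlier bound, valid for all sets and all energies, whose constant tends to $1$ as $n\to\infty$. Our aim is to prove such a bound, with an error smaller than any negative power of $n$.

\smallskip
\noindent{\bf Heuristics about the role of the dimension.} Choose units in which $\lb$ is of order $n$. Each component of a typical momentum is then of order $1$, whereas its length is of order $\sqrt n$. A reflection at the boundary changes only one component, so a typical trajectory needs many reflections before it can close. Since closed trajectories are responsible for the fine structure of the spectrum, $N_\Om/W$ should vary slowly. It should therefore be close to its average against the heat kernel, and for the heat trace the sharp semiclassical bound is elementary. This picture is only a guide and is not used in the proofs.

\smallskip
\noindent{\bf Strategy.} We first replace the Dirichlet Laplacian by the operator
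\[
K=e^{\Delta/2}\,1_\Om\,e^{\Delta/2}.
\]
The comparison is Jensen's inequality, in the spirit of \cite{B72}, and truncated convolutions of this kind go back to Kac \cite{K54}. The benefit is that $\Tr K^2$ and the Hilbert--Schmidt norm of the ``force'' $[\nabla,K]$ are explicit, however rough $\Om$ is.

We then prove a Thomas--Reiche--Kuhn sum rule for $K$, modelled on the trace identities of Harrell and Stubbe \cite{HS97,HS11}. It expresses the difference between a smoothed counting function and a multiple of $\Tr K^2$ in terms of the force, with a gain of $1/n$. This already yields an error $O(n^{-1/4})$.

To go further, we must estimate the force inside very narrow spectral windows. We add to $1_\Om$ a multiple $t\beta$ of a nonnegative function which dominates the gradient of $1_\Om$, up to a remainder that $K$ hardly sees. The force in a window is then bounded by the $t$-derivative of the counting function itself. The use of a monotone coupling constant is borrowed from spectral averaging \cite{BS75,W81}. We end up with a differential inequality in $t$, which provides one good value of $t$, and one is enough by monotonicity.

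\subsection{Main results}
The scalar quantity which controls the spectrum in our estimates is the heat loss
\[
J_\Om(t)=\int_{\Rn\setminus\Om}e^{t\Delta}1_\Om\in(0,|\Om|),
\]
where $e^{t\Delta}$ is the heat semigroup of $\Rn$. It is a classical substitute for $\sqrt{t/\pi}$ times the perimeter, see \cite{Le94}, and is finite for every set of finite measure. We begin with the estimate which follows from the sum rule alone.

\begin{theorem}\label{main_poly}
There is an absolute constant $C$ such that, for every $n\ge2$, every open set $\Om\subset\Rn$ of finite measure and every $\lb>0$,
\[
N_\Om(\lb)\le\big(1+Cn^{-1/4}\big)\,W(\lb)\Big(|\Om|-\frac12J_\Om\Big(\frac{n}{16\lb}\Big)\Big).
\]
\end{theorem}

The main result of the paper is that the error is superpolynomially small.

\begin{theorem}\label{main_exp}
There are absolute constants $C,c>0$ such that, with $\eps_n=C\exp(-cn^{1/8})$, for every $n\ge2$, every open set $\Om\subset\Rn$ of finite measure and every $\lb>0$,
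\begin{equation}\label{eq:main}
N_\Om(\lb)\le(1+\eps_n)\,W(\lb)\Big(|\Om|-\frac12J_\Om\Big(\frac{n}{16\lb}\Big)\Big).
\end{equation}
\end{theorem}

No compactness argument is involved, so the constants could be computed. By Weyl's law, $1+\eps_n$ cannot be replaced by a number smaller than $1$. The boundary term absorbs $\eps_n$ over a very long range of indices.

\begin{corollary}\label{cor_polya}
For every open set $\Om\subset\Rn$ of finite measure,
\begin{align*}
\lb_k(\Om)&\ge(1+\eps_n)^{-2/n}\Lambda_k(\Om)&&\text{for all }k\ge1,\\
\lb_k(\Om)&>\Lambda_k(\Om)&&\text{for all }k\le(64\eps_n)^{-n}.
\end{align*}
In particular, for $n$ large, P\'olya's inequality holds for the first $\exp(\frac c2n^{9/8})$ eigenvalues of every such set.
\end{corollary}

For the minimization of $\lb_k$ at fixed volume, we obtain the near optimality of the ball and a stability statement.

\begin{corollary}\label{cor_opt}
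Let $\lb_k^*=\inf\{\lb_k(\Om):|\Om|=|B|\}$. Then
\[
\liminf_{k\to\infty}\frac{\lb_k^*}{\lb_k(B)}\ge(1+\eps_n)^{-2/n}.
\]
Moreover, if $\lb_k(\Om)\le(1+\delta)^{2/n}\Lambda_k(\Om)$ for some $k\ge1$ and $\delta\ge0$, then
\[
J_\Om\Big(\frac{n}{16\lb_k(\Om)}\Big)\le2(\delta+\eps_n)|\Om|.
\]
\end{corollary}

We stress that we do not prove the full conjecture \eqref{eq:polya} in any dimension. Section \ref{ssec:limits} explains what is missing.

\subsection{Outline of the paper}
Section \ref{sec:prelim} contains the estimates on the heat semigroup, the comparison operators and their sum rule. In Section \ref{sec:poly} we compare the counting function with $\Tr K^2$ and deduce Theorem \ref{main_poly}. Section \ref{sec:exp} treats narrow windows and proves Theorem \ref{main_exp}. The corollaries and an extension to the fractional Laplacian are in Section \ref{sec:disc}.

\section{Some preliminary estimates}\label{sec:prelim}

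We write $a\lesssim b$ when $a\le Cb$ with an \emph{absolute} constant $C$; in particular $C$ never depends on $n$. The norm and scalar product of $L^2(\Rn)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$, and the Fourier transform is unitary. We let $P_t=e^{t\Delta}$, with kernel $p_t$, and $G$ is a standard Gaussian vector of $\Rn$. We fix
\[
m=\frac n2,\qquad\sigma=\frac n4,\qquad w=W(\sigma),\qquad\theta=\frac{m^me^{-m}}{\Gamma(m+1)}.
\]
Since $W(s)=s^m/((4\pi)^m\Gamma(m+1))$, a direct computation and Stirling's formula give
\begin{equation}\label{eq:theta}
\int_0^\infty e^{-2s}\,dW(s)=p_2(0)=(8\pi)^{-m},\qquad e^{2\sigma}p_2(0)=\frac w\theta\lesssim\sqrt n\,w.
\end{equation}

\smallskip
\noindent{\bf The heat loss.} With $\chi=1_\Om$, we have
\begin{equation}\label{eq:J}
J_\Om(t)=\int_{\Rn}\big(1-e^{-t|q|^2}\big)|\widehat\chi(q)|^2dq=\frac12\|\chi-P_t\chi\|_{L^1}.
\end{equation}
In particular $J_\Om$ is continuous and increasing. It is enough to work at a single energy.

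\begin{lemma}\label{lem_reduction}
Let $n\ge16$ and $0<r\le1$. Assume that every bounded open set $\Om\subset\Rn$ satisfies
\begin{equation}\label{eq:goal}
N_\Om(\sigma-2r)\le e^{4r}w\Big(|\Om|-\frac12J_\Om\Big(\frac12\Big)\Big).
\end{equation}
Then \eqref{eq:main} holds, with $e^{12r}$ in place of $1+\eps_n$, for every open set of finite measure and every $\lb>0$.
\end{lemma}
\begin{proof}
Let $\lb=\sigma-2r$, so that $\lb\ge n/8$. Then $w=(1+2r/\lb)^{2\sigma}W(\lb)\le e^{8r}W(\lb)$ and $n/(16\lb)\le1/2$. This gives the claim at this value of $\lb$, hence at every value by scaling. For unbounded $\Om$, let $\Om_R=\Om\cap RB$. If $\lb'>\lb$, then $N_\Om(\lb)\le N_{\Om_R}(\lb')$ for large $R$, because $\lb_k(\Om_R)\to\lb_k(\Om)$. We let $R\to\infty$, using \eqref{eq:J}, and then $\lb'\to\lb$.
\end{proof}

For bounded $n$, both theorems follow from \eqref{eq:LY} by enlarging $C$, since $J_\Om<|\Om|$. We may therefore assume in their proofs that $n$ is larger than any fixed absolute constant.

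\begin{lemma}\label{lem_riesz}
If $W(\lb)|\Om|=k\ge1$, then $J_\Om\big(\frac n{16\lb}\big)\ge\frac1{32}k^{-1/n}|\Om|$.
\end{lemma}
\begin{proof}
By Riesz's rearrangement inequality \cite[Theorem 3.7]{LL}, $\langle\chi,P_t\chi\rangle$ is largest for a ball at fixed volume. So we may assume $\Om=RB$. Then $J_\Om(t)/|\Om|$ is the probability that $|X+\sqrt{2t}\,G|>R$, where $X$ is uniform in $RB$ and independent of $G$. Put $d=\sqrt{t/2}$. This event occurs if $G\cdot X/|X|>1/2$ and $|X|>R-d$. These two conditions are independent, and the first has probability greater than $1/4$. Hence
\[
\frac{J_\Om(t)}{|\Om|}\ge\frac14\big(1-e^{-nd/R}\big)\ge\frac18\min\Big\{1,\frac{nd}R\Big\}.
\]
Since $\Gamma(m+1)\le m^m$, we have $\omega_n^{2/n}\ge2\pi/n$, so $R\sqrt\lb=2\pi\omega_n^{-2/n}k^{1/n}\le nk^{1/n}$. For $t=n/(16\lb)$ this gives $nd/R\ge\sqrt{n/32}\,k^{-1/n}\ge\frac14k^{-1/n}$.
\end{proof}

\begin{lemma}\label{lem_grad}
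For bounded $f$, $s>0$ and $R>0$, we have $|\nabla P_sf|\le(2s)^{-1/2}\|f\|_{L^\infty}$ and
\[
|\nabla P_sf|\le s^{-1/2}\Big(R\,P_s|f|+2e^{-R^2/8}(P_sf^2)^{1/2}\Big).
\]
\end{lemma}
\begin{proof}
For a unit vector $v$, $\partial_vP_sf(x)=(2s)^{-1/2}\,\mathbb E\big[(G\cdot v)f(x+\sqrt{2s}\,G)\big]$. The first bound follows. For the second, we split the expectation according to whether $|G\cdot v|\le R$. On the complement we use the Cauchy--Schwarz inequality and $\mathbb E[G_1^21_{|G_1|>R}]\le e^{-R^2/4}\mathbb E[G_1^2e^{G_1^2/4}]=2^{3/2}e^{-R^2/4}$.
\end{proof}

\smallskip
\noindent{\bf The comparison operators.} We call \emph{weight} a measurable function $\psi:\Rn\to[0,2]$ such that $0<\int\psi<\infty$ and $|x|^2\psi$ is bounded. The indicator of a bounded open set is a weight. We set
\[
A=P_{1/2},\qquad K=K_\psi=A\psi A.
\]
The operator $K$ is nonnegative and trace class, with norm at most $2$. It is injective, since $Au$ is real analytic for every $u\in L^2$. Let $(u_j)_{j\ge1}$ be a real orthonormal basis of eigenfunctions, with eigenvalues
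\[
\mu_j=e^{-s_j},\qquad-\log2\le s_1\le s_2\le\dots
\]

For a distribution $f$ with $P_{1/4}f\in L^2$, the operator $AfA$ has the Fourier kernel $(2\pi)^{-n/2}e^{-|\xi|^2/2}\widehat f(\xi-\eta)e^{-|\eta|^2/2}$. A Gaussian integration gives
\begin{equation}\label{eq:HS}
\|AfA\|_\HS^2=p_2(0)\|P_{1/4}f\|^2.
\end{equation}
Similarly, since $p_1^2=p_2(0)p_{1/2}$, for bounded $f\ge0$ we have
\begin{equation}\label{eq:trace}
\Tr(AfA\,K)=p_2(0)\int fP_{1/2}\psi.
\end{equation}
We attach to $\psi$ a volume and a boundary quantity,
\[
V(\psi)=\langle\psi,P_{1/2}\psi\rangle,\qquad\J(\psi)=\int|1-\psi|P_{1/2}\psi+\|\nabla P_{1/4}\psi\|^2,
\]
and the force $\F=(\F_1,\dots,\F_n)$, where $\F_i=e^\sigma[\partial_i,K]=e^\sigma A(\partial_i\psi)A$. The squared Hilbert--Schmidt norm of a vector of operators is the sum of those of its components. By \eqref{eq:theta} and \eqref{eq:HS},
\begin{equation}\label{eq:two}
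\theta e^{2\sigma}\Tr K^2=wV(\psi),\qquad\|\F\|_\HS^2\lesssim\sqrt n\,w\,\J(\psi).
\end{equation}
By \eqref{eq:J} and the inequality $ze^{-z/2}\le2(1-e^{-z/2})$,
\begin{equation}\label{eq:indicator}
V(1_\Om)=|\Om|-J_\Om(\tfrac12),\qquad\J(1_\Om)\le3J_\Om(\tfrac12).
\end{equation}

\begin{lemma}\label{lem_compare}
If $\Om$ is bounded and $\psi=1_\Om$, then $s_k\le\lb_k(\Om)$ for every $k$.
\end{lemma}
\begin{proof}
Let $u$ be a normalized element of the span of the first $k$ Dirichlet eigenfunctions, extended by zero. By Jensen's inequality,
\[
\langle u,P_1u\rangle=\int e^{-|\xi|^2}|\widehat u|^2\ge e^{-\|\nabla u\|^2}\ge e^{-\lb_k(\Om)}.
\]
So the $k$-th eigenvalue of $1_\Om A^21_\Om$ is at least $e^{-\lb_k(\Om)}$. This operator has the same nonzero eigenvalues as $K$.
\end{proof}

The number $s_j$ is close to the kinetic energy $e_j=\|\nabla u_j\|^2$.

\begin{lemma}\label{lem_kinetic}
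If $v$ belongs to the span of the $u_j$ with $s_j\le s$, then $\|\nabla v\|^2\le(s+1)\|v\|^2$. Moreover,
\[
\sum_j\mu_j^2\,|s_j-e_j|\le2p_2(0)\J(\psi).
\]
\end{lemma}
\begin{proof}
Let $\|v\|=1$. Since $A^{-1}v=\psi AK^{-1}v$ and $\psi^2\le2\psi$, Jensen's inequality gives
\[
e^{\|\nabla v\|^2}\le\|A^{-1}v\|^2\le2\langle K^{-1}v,v\rangle\le2e^s.
\]
Next let $v_j=\mu_j^{-1/2}Au_j$, so that $\int\psi v_j^2=1$. Again by Jensen's inequality,
\[
e^{-e_j}\le\|Au_j\|^2=\mu_j\int v_j^2,\qquad e^{e_j}\le\|A^{-1}u_j\|^2=\mu_j^{-1}\int\psi^2v_j^2.
\]
Using $\log y\le y-1$, we obtain $s_j-e_j\le\int(1-\psi)v_j^2$ and $e_j-s_j\le\int\psi(\psi-1)v_j^2$. Hence $|s_j-e_j|\le2\int|1-\psi|v_j^2$. Finally $\sum_j\mu_j^2\int|1-\psi|v_j^2=\Tr(A|1-\psi|A\,K)$, and we apply \eqref{eq:trace}.
\end{proof}

\smallskip
\noindent{\bf The sum rule.} Let $D_{jk}=\langle u_j,\nabla u_k\rangle\in\Rn$. Then $D_{jk}=-D_{kj}$,
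\begin{equation}\label{eq:D}
\sum_k|D_{jk}|^2=e_j,\qquad\langle u_j,\F u_k\rangle=e^\sigma(\mu_k-\mu_j)D_{jk}.
\end{equation}

\begin{lemma}\label{lem_sumrule}
We have $D_{jk}=0$ whenever $s_j=s_k$. Let $F\in C^1(\R)$ be such that $e^{2s}(|F|+|F'|)$ is bounded, and define the symmetric function
\[
\Theta(s,s')=\frac{F'(s)+F'(s')}2-\frac{F(s')-F(s)}2\coth\frac{s'-s}2,\qquad s\ne s'.
\]
Then
\begin{equation}\label{eq:sumrule}
\sum_j\big(s_jF'(s_j)+mF(s_j)\big)=\sum_jF'(s_j)(s_j-e_j)+\sum_{j,k:\,s_j\ne s_k}|D_{jk}|^2\,\Theta(s_j,s_k).
\end{equation}
\end{lemma}
\begin{proof}
We have $[A,x_i]=\partial_iA$, and so $[K,x_i]=K\partial_i+\partial_iK$. From $u_j=\mu_j^{-1}A\psi Au_j$, the identity $\|\sqrt\psi Au_j\|^2=\mu_j$ and the boundedness of $|x|^2\psi$, we get $\|xu_j\|\le C_{n,\psi}\,\mu_j^{-1/2}$. Also $e_j\le s_j+1\le\mu_j^{-1}$ by Lemma \ref{lem_kinetic}.

With $x_{jk}=\langle u_j,xu_k\rangle$, the commutation relation reads
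\[
(\mu_j-\mu_k)x_{jk}=(\mu_j+\mu_k)D_{jk}.
\]
This proves the first assertion. By Parseval's identity, $\sum_kx_{kj}\cdot D_{kj}=\int u_j\,x\cdot\nabla u_j=-m$. Therefore
\begin{equation}\label{eq:TRK}
\sum_{k:\,s_k\ne s_j}|D_{jk}|^2\coth\frac{s_k-s_j}2=m.
\end{equation}
The sum of the absolute values of the terms is at most $\|xu_j\|\|\nabla u_j\|\le C_{n,\psi}\,\mu_j^{-1}$. By \eqref{eq:D} and \eqref{eq:TRK},
\[
\sum_j\big(e_jF'(s_j)+mF(s_j)\big)=\sum_{j,k:\,s_j\ne s_k}|D_{jk}|^2\Big(F'(s_j)+F(s_j)\coth\frac{s_k-s_j}2\Big).
\]
All series converge absolutely, because $|F(s_j)|+|F'(s_j)|=O(\mu_j^2)$ and $\sum\mu_j<\infty$. Symmetrizing in $j$ and $k$ gives \eqref{eq:sumrule}.
\end{proof}

\section{Proof of Theorem \ref{main_poly}: the polynomial bound}\label{sec:poly}

From now on $n\ge16$. Fix a smooth nonincreasing function $\varphi:\R\to[0,1]$, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[2,\infty)$, with $\varphi'<0$ on $[-1,1]$. Let $\D=\{1,\frac12,\frac14,\dots\}$. For $r\in\D$ we put
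\[
\varphi_r(s)=\varphi\Big(\frac{s-\sigma}r\Big),\qquad\Nn_r(\psi)=\frac1w\sum_j\varphi_r(s_j),\qquad c_r=\frac1w\int_0^\infty\varphi_r\,dW.
\]
Note that $c_r\le(1+2r/\sigma)^{2\sigma}\le e^{4r}$. By Lemma \ref{lem_compare}, for bounded $\Om$,
\begin{equation}\label{eq:count}
N_\Om(\sigma-2r)\le w\,\Nn_r(1_\Om).
\end{equation}
Let $\Pi_r$ be the orthogonal projection onto the span of the $u_j$ with $|s_j-\sigma|\le r$. Both theorems rest on the following estimate.

\begin{proposition}\label{prop_master}
For every weight $\psi$ and every $r\in\D$,
\begin{equation}\label{eq:master}
\big|\Nn_r(\psi)-c_rV(\psi)\big|\lesssim\frac{\J(\psi)}{\sqrt n}+\frac1{nw}\sum_{\rho\in\D,\ \rho\ge r}\frac{\|\Pi_\rho\F\Pi_\rho\|_\HS^2}{\rho^2}.
\end{equation}
In particular,
\begin{equation}\label{eq:crude}
\big|\Nn_r(\psi)-c_rV(\psi)\big|\lesssim\frac{\J(\psi)}{\sqrt n\,r^2}.
\end{equation}
\end{proposition}

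We first construct the function to which the sum rule is applied. It solves Stein's equation for a Gamma distribution. Let $E(s)=e^{-2(s-\sigma)}$ and $T_r=[\sigma-2r,\sigma+2r]$.

\begin{lemma}\label{lem_stein}
There is $F\in C^\infty(\R)$ such that $sF'+mF=\varphi_r-c_r\theta E$ and
\[
|F|+|F'|\lesssim\frac En,\qquad|F'''|\lesssim\frac{E+r^{-2}1_{T_r}}n.
\]
\end{lemma}
\begin{proof}
We take $F=F_0-c_r\theta F_1$, where
\[
F_0(s)=\int_0^1\varphi_r(su)u^{m-1}du,\qquad F_1(s)=\int_0^1E(su)u^{m-1}du.
\]
This function is smooth and solves the equation. We shall use that, for $0\le l\le3$,
\begin{equation}\label{eq:gamma}
\int_0^\infty e^{m(1-u)}u^{m+l-1}du=\frac{e^m\Gamma(m+l)}{m^{m+l}}\lesssim\frac1{n\theta}.
\end{equation}

\smallskip
\noindent{\bf Case $s\le\sigma+2$.} Here $E(s)\gtrsim1$. For $0\le u\le1$ we have $E(su)=E(s)e^{2s(1-u)}\le e^4E(s)e^{m(1-u)}$. Differentiating under the integral and using \eqref{eq:gamma}, we get $\theta|F_1^{(l)}|\lesssim E/n$ for $l\le3$.

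As for $F_0$, it takes values in $[0,1/m]$ and is constant on $(-\infty,\sigma-2r]$. On $[\sigma-2,\sigma+2]$ we have $s\ge n/8$ and
\[
sF_0'=\varphi_r-mF_0,\qquad sF_0''=\varphi_r'-(m+1)F_0',\qquad sF_0'''=\varphi_r''-(m+2)F_0''.
\]
These give in turn $|F_0'|\lesssim1/n$, $|F_0''|\lesssim(1+r^{-1}1_{T_r})/n$ and $|F_0'''|\lesssim(1+r^{-2}1_{T_r})/n$.

\smallskip
\noindent{\bf Case $s>\sigma+2$.} By \eqref{eq:theta} and the definition of $c_r$, we have $\int_0^\infty(\varphi_r-c_r\theta E)\,dW=0$. Since $\varphi_r(su)=0$ for $u\ge1$, it follows that
\[
F(s)=c_r\theta\int_1^\infty E(su)u^{m-1}du.
\]
For $u\ge1$ we have $E(su)\le E(s)e^{m(1-u)}$, so \eqref{eq:gamma} gives $|F^{(l)}|\lesssim E/n$ for $l\le3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_master}]
We apply \eqref{eq:sumrule} to the function $F$ of Lemma \ref{lem_stein}. By \eqref{eq:two}, the left-hand side equals $w(\Nn_r(\psi)-c_rV(\psi))$. By Lemma \ref{lem_kinetic} and \eqref{eq:theta},
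\begin{equation}\label{eq:first}
\sum_j|F'(s_j)||s_j-e_j|\lesssim\frac{e^{2\sigma}p_2(0)}n\J(\psi)\lesssim\frac{w\J(\psi)}{\sqrt n}.
\end{equation}

To estimate $\Theta$, let $s<s'$, $a=s'-s$ and $\delta=e^{\sigma-s}-e^{\sigma-s'}$. Then $\delta^2$ is comparable to $E(s)\min\{1,a\}^2$. The bound on $F'$ gives $|F(s')-F(s)|\lesssim\min\{1,a\}E(s)/n$, whence
\begin{equation}\label{eq:theta1}
|\Theta(s,s')|\lesssim\frac{E(s)}n.
\end{equation}
When $a\le1$, we have $\frac12\coth\frac a2=\frac1a+O(a)$, and the error formula of the trapezoidal rule gives
\begin{equation}\label{eq:theta2}
\Theta(s,s')=\frac1{2a}\int_s^{s'}(y-s)(s'-y)F'''(y)\,dy+O\Big(\frac{a^2E(s)}n\Big).
\end{equation}
Call the pair $(s,s')$ \emph{singular} if $a\le1$ and $[s,s']$ meets $T_r$. If it is not singular, then $|\Theta|\lesssim\delta^2/n$, by \eqref{eq:theta1} when $a>1$ and by \eqref{eq:theta2} when $a\le1$.

If it is singular, let $d=\max\{r,a\}$. Then $s$ and $s'$ are within $3d$ of $\sigma$, so $E(s)$ is comparable to $1$. Using \eqref{eq:theta2} when $a\le r$ and \eqref{eq:theta1} when $a>r$, we find
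\[
|\Theta(s,s')|\lesssim\frac{\delta^2}{nd^2}.
\]
If $d>1/3$, this is again $\lesssim\delta^2/n$. Otherwise there is $\rho\in\D$ with $3d\le\rho<6d$. Then $\rho\ge r$, both $s$ and $s'$ lie in $[\sigma-\rho,\sigma+\rho]$, and $|\Theta|\lesssim\delta^2/(n\rho^2)$.

For $(s,s')=(s_j,s_k)$ we have $\delta^2|D_{jk}|^2=|\langle u_j,\F u_k\rangle|^2$ by \eqref{eq:D}. Summing over all pairs,
\[
\sum_{j,k}|D_{jk}|^2|\Theta(s_j,s_k)|\lesssim\frac1n\Big(\|\F\|_\HS^2+\sum_{\rho\in\D,\ \rho\ge r}\frac{\|\Pi_\rho\F\Pi_\rho\|_\HS^2}{\rho^2}\Big).
\]
Together with \eqref{eq:two} and \eqref{eq:first}, this is \eqref{eq:master}. Bounding each $\|\Pi_\rho\F\Pi_\rho\|_\HS$ by $\|\F\|_\HS$ gives \eqref{eq:crude}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_poly}]
Let $\Om$ be bounded and $J=J_\Om(1/2)$. By \eqref{eq:indicator}, \eqref{eq:count} and \eqref{eq:crude},
\[
N_\Om(\sigma-2r)\le w\Big(e^{4r}(|\Om|-J)+\frac{C_*J}{\sqrt n\,r^2}\Big)
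\]
for some absolute $C_*$. For $n$ large, choose $r\in\D$ with $2C_*\le\sqrt n\,r^2<8C_*$. Then \eqref{eq:goal} holds with $r\lesssim n^{-1/4}$, and Lemma \ref{lem_reduction} concludes the proof.
\end{proof}

\section{Proof of Theorem \ref{main_exp}: the superpolynomial bound}\label{sec:exp}

In view of Lemma \ref{lem_reduction}, the goal is the following statement.

\begin{proposition}\label{prop_exp}
There is an absolute constant $c_0\in(0,1/2)$ such that, for every integer $L$ with $1\le L\le c_0n^{1/8}$, every bounded open set satisfies \eqref{eq:goal} with $r=2^{-L}$.
\end{proposition}

The proof has three steps.
\begin{itemize}
\item In Section \ref{ssec:majorant} we build an increasing family of weights $\psi_t=1_\Om+t\beta$, whose gradients are dominated by $\beta$ up to an exponentially small remainder.
\item In Section \ref{ssec:window} we bound the force in each window by the derivative in $t$ of the corresponding counting function.
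\item In Section \ref{ssec:choice} we find a small $t$ at which all these derivatives are under control.
\end{itemize}
Throughout, $\Om$ is bounded, $\chi=1_\Om$, $J=J_\Om(1/2)>0$, and $L\ge1$ is an integer.

\subsection{A majorant for the gradient}\label{ssec:majorant}
We set
\[
h=|\chi-P_{1/2}\chi|,\qquad\gamma(s)=\sqrt{\frac L{\pi s}}\,e^{-Ls},\qquad\beta=\int_0^\infty\gamma(s)P_sh\,ds.
\]
Since $\gamma$ is a probability density on $(0,\infty)$, \eqref{eq:J} gives
\[
0\le h,\beta\le1,\qquad\int h=\int\beta=2J.
\]
The function $|x|^2h$ is bounded. So is $|x|^2\beta$, because $|x|^2P_sh\le2P_s(|\cdot|^2h)+4ns$. Hence
\[
\psi_t=\chi+t\beta,\qquad0\le t\le1,
\]
is a weight. From \eqref{eq:J} and $\|\beta\|^2\le2J$ we get
\begin{equation}\label{eq:psit}
\int\big(1-e^{-|q|^2/2}\big)|\widehat{\psi_t}|^2\le6J.
\end{equation}
Also $\int|1-\psi_t|P_{1/2}\psi_t\le\int(1-\chi+\beta)P_{1/2}(\chi+\beta)\le7J$. Therefore
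\begin{equation}\label{eq:VJ}
\J(\psi_t)\lesssim J,\qquad0\le\frac d{dt}V(\psi_t)=2\langle\beta,P_{1/2}\psi_t\rangle\le8J.
\end{equation}

\begin{lemma}\label{lem_split}
For every $t\in[0,1]$ we can write $\nabla\psi_t=Y+Z$, in the sense of distributions, with
\[
|Y|\lesssim L^2\beta\quad\text{a.e.},\qquad\|P_{1/4}Z\|^2\lesssim4^{-L}J.
\]
\end{lemma}
\begin{proof}
We use the filter $\kappa(-\Delta)$, where
\[
\kappa(z)=1-\Big(\frac z{z+8L}\Big)^L.
\]

\smallskip
\noindent{\bf Step 1. High frequencies.} For $z\ge0$ we have $(z/8L)^{2L}e^{-z/4}\le e^{-2L}$ and $ze^{-z/4}\lesssim1-e^{-z/2}$. By \eqref{eq:psit}, the field $Z_0=\nabla(1-\kappa(-\Delta))\psi_t$ satisfies
\[
\|P_{1/4}Z_0\|^2=\int|q|^2e^{-|q|^2/2}\Big(\frac{|q|^2}{|q|^2+8L}\Big)^{2L}|\widehat{\psi_t}|^2\lesssim4^{-L}J.
\]

\smallskip
\noindent{\bf Step 2. The filter as a mixture of heat kernels.} Let $\ell_j$ be the Laguerre polynomials. The Laplace transform of $Me^{-Ms}\ell_j(Ms)$ is $\frac M{z+M}(\frac z{z+M})^j$. Taking $M=8L$ and summing over $0\le j<L$, we obtain
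\[
\kappa(z)=\int_0^\infty e^{-sz}\nu(s)\,ds,\qquad\nu(s)=8Le^{-8Ls}\sum_{j=0}^{L-1}\ell_j(8Ls).
\]
The classical bound $|\ell_j(y)|\le e^{y/2}$ for $y\ge0$, see \cite[(7.21.3)]{Sz}, gives $|\nu(s)|\le8L^2e^{-4Ls}$. In particular
\begin{equation}\label{eq:nu}
|\nu(s)|\big(1+\sqrt{L/s}\big)\lesssim L^2\widetilde\gamma(s),\qquad\widetilde\gamma(s):=e^{-2Ls}\gamma(s).
\end{equation}
We shall also need
\begin{equation}\label{eq:conv}
(\widetilde\gamma*\gamma)(s)=\frac L\pi e^{-Ls}\int_0^s\frac{e^{-2Ly}}{\sqrt{y(s-y)}}\,dy\lesssim\gamma(s).
\end{equation}
Indeed, the integral over $(0,s/2)$ is at most $\sqrt{\pi/(Ls)}$, and the one over $(s/2,s)$ is at most $\frac\pi2e^{-Ls}\lesssim(Ls)^{-1/2}$.

\smallskip
\noindent{\bf Step 3. Low frequencies.} Let $g=\min\{1,(2P_{1/2}\chi-\frac12)_+\}$. Where $h<1/4$, we have $g=\chi$ and $\nabla g=0$. Everywhere, $|\nabla g|\le2$ by Lemma \ref{lem_grad}. Thus $|\nabla g|\le8h$ and $|\chi-g|\le4h$. We write $\psi_t=g+f$, so that $|f|\le4h+\beta$ and $\|f\|^2\lesssim J$.

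We use $|\nabla P_sg|\le P_s|\nabla g|$, and Lemma \ref{lem_grad} for $f$ with $R=4\sqrt L$. This gives
\[
|\nabla P_s\psi_t|\lesssim\big(1+\sqrt{L/s}\big)P_s(h+\beta)+e^{-2L}s^{-1/2}(P_sf^2)^{1/2}.
\]
We integrate against $|\nu|$. By \eqref{eq:nu} and \eqref{eq:conv}, the first term contributes at most a constant times
\[
L^2\int_0^\infty(\widetilde\gamma+\widetilde\gamma*\gamma)(s)P_sh\,ds\lesssim L^2\beta.
\]
By Minkowski's inequality, the second contributes a function of $L^2$ norm $\lesssim L^{3/2}e^{-2L}\|f\|\lesssim2^{-L}\sqrt J$. So there are an absolute $C$ and $\zeta\ge0$ such that
\[
|\nabla\kappa(-\Delta)\psi_t|\le CL^2\beta+\zeta,\qquad\|\zeta\|^2\lesssim4^{-L}J.
\]
Truncating the length of this vector field at $CL^2\beta$, we write it as $Y+Z_1$ with $|Y|\le CL^2\beta$ and $|Z_1|\le\zeta$. We take $Z=Z_0+Z_1$.
\end{proof}

\subsection{The force in a spectral window}\label{ssec:window}
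We abbreviate $\Nn_\rho(t)=\Nn_\rho(\psi_t)$ and $V(t)=V(\psi_t)$. The operators $K$, $\F$ and $\Pi_\rho$ are now those of $\psi_t$.

\begin{lemma}\label{lem_window}
For every $\rho\in\D$, the function $\Nn_\rho$ is $C^1$ and nondecreasing on $[0,1]$, and
\[
\|\Pi_\rho\F\Pi_\rho\|_\HS^2\lesssim\sqrt n\,w\,\big(L^2\rho^2\Nn_\rho'(t)+4^{-L}J\big).
\]
\end{lemma}
\begin{proof}
We have $w\Nn_\rho(t)=\Tr\phi(K)$, where $\phi(\mu)=\varphi_\rho(-\log\mu)$ is smooth on $[0,2]$, nondecreasing, and vanishes near $0$. The derivative of $K$ in $t$ is the nonnegative trace class operator $A\beta A$. Hence $\Nn_\rho$ is $C^1$ and
\[
w\Nn_\rho'(t)=\Tr\big(\phi'(K)A\beta A\big)\ge0.
\]
(This formula is clear for polynomials vanishing at $0$, and extends by approximation in $C^1([0,2])$.) Since $\phi'(e^{-s})\gtrsim e^\sigma/\rho$ for $|s-\sigma|\le\rho$, we deduce, writing $\Pi=\Pi_\rho$,
\begin{equation}\label{eq:wegner}
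e^\sigma\Tr(\Pi A\beta A)\lesssim\rho\,w\,\Nn_\rho'(t).
\end{equation}

Let $X_i=\Pi\F_i\Pi$, a self-adjoint operator of finite rank. By \eqref{eq:D}, $X_i=[\Pi\partial_i\Pi,S]$ with $S=(e^\sigma K-1)\Pi$. The norm of $S$ is at most $e^\rho-1\le2\rho$. By Lemma \ref{lem_kinetic}, $\|\nabla\Pi v\|^2\le(\sigma+2)\|v\|^2\le n\|v\|^2$. Therefore
\begin{equation}\label{eq:column}
\Big(\sum_i\|X_iv\|^2\Big)^{1/2}\le4\rho\sqrt n\,\|v\|\qquad\text{for all }v\in L^2(\Rn).
\end{equation}

With the decomposition of Lemma \ref{lem_split},
\[
\|X\|_\HS^2=\sum_i\Tr(X_i\F_i)=e^\sigma\sum_i\Tr(X_iAY_iA)+e^\sigma\sum_i\Tr(X_iAZ_iA).
\]
For the first sum, let $k_x=\Pi\,p_{1/2}(\cdot-x)$. Then $\Tr(X_iAY_iA)=\int Y_i(x)\langle k_x,X_ik_x\rangle\,dx$ and $\Tr(\Pi A\beta A)=\int\beta(x)\|k_x\|^2dx$. By the Cauchy--Schwarz inequality, \eqref{eq:column} and \eqref{eq:wegner},
\[
e^\sigma\Big|\sum_i\Tr(X_iAY_iA)\Big|\le4\rho\sqrt n\,e^\sigma\int|Y(x)|\,\|k_x\|^2dx\lesssim L^2\rho^2\sqrt n\,w\,\Nn_\rho'(t).
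\]
For the second sum, \eqref{eq:HS} and \eqref{eq:theta} give
\[
e^\sigma\Big|\sum_i\Tr(X_iAZ_iA)\Big|\le\|X\|_\HS\big(e^{2\sigma}p_2(0)\|P_{1/4}Z\|^2\big)^{1/2}\lesssim\|X\|_\HS\big(\sqrt n\,w\,4^{-L}J\big)^{1/2}.
\]
Young's inequality concludes the proof.
\end{proof}

\subsection{Choice of the coupling constant}\label{ssec:choice}
Let $\D_L=\{1,\frac12,\dots,2^{-L}\}$, which has at most $2L$ elements, and
\[
\Sigma(t)=\sum_{\rho\in\D_L}\Nn_\rho(t).
\]
We insert Lemma \ref{lem_window} and \eqref{eq:VJ} into \eqref{eq:master}. Since $\sum_{\rho\in\D_L}\rho^{-2}4^{-L}\le2$, there is an absolute $C_0$ such that
\begin{equation}\label{eq:closed}
|\Nn_r(t)-c_rV(t)|\le\frac{C_0}{\sqrt n}\big(J+L^2\Sigma'(t)\big)\qquad\text{for all }r\in\D_L,\ t\in[0,1].
\end{equation}
We fix $t_0=1/32$ and $C_1=16e^4$.

\begin{lemma}\label{lem_goodt}
If $c_0$ is a small enough absolute constant and $L\le c_0n^{1/8}$, there exists $t\in[0,t_0]$ with $\Sigma'(t)\le2C_1LJ$.
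\end{lemma}
\begin{proof}
Let $U(t)=\sum_{r\in\D_L}(\Nn_r(t)-c_rV(t))$. By \eqref{eq:crude} and \eqref{eq:VJ},
\begin{equation}\label{eq:apriori}
|U(t)|\lesssim4^LJ,\qquad U'(t)\ge\Sigma'(t)-C_1LJ.
\end{equation}
Assume that $\Sigma'>2C_1LJ$ on the whole of $[0,t_0]$. Then $U'\ge\Sigma'/2\ge J$ on this interval. Summing \eqref{eq:closed} over $r$, we get
\[
|U|\le\eta\,U',\qquad\eta:=\frac{6C_0L^3}{\sqrt n}\le\frac{6C_0c_0^4}L.
\]
If $U(t_0/2)\ge0$, then $U(3t_0/4)\ge Jt_0/4$, and integrating $U'\ge U/\eta$ gives $U(t_0)\ge\frac{Jt_0}4e^{t_0/(4\eta)}$. If $U(t_0/2)<0$, the same argument run backwards gives this lower bound for $-U(0)$. In both cases \eqref{eq:apriori} yields
\[
\exp\Big(\frac{t_0L}{24C_0c_0^4}\Big)\lesssim4^L.
\]
When $c_0$ is small enough, this is false for every $L\ge1$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Proposition \ref{prop_exp}]
The hypothesis implies $n\ge16$. Let $r=2^{-L}$, and let $t$ be given by Lemma \ref{lem_goodt}. Since $L^3\le c_0^4\sqrt n$, after decreasing $c_0$ the right-hand side of \eqref{eq:closed} at this $t$ is at most $J/4$. By \eqref{eq:indicator} and \eqref{eq:VJ}, $V(t)\le|\Om|-J+8t_0J=|\Om|-\frac34J$. Using \eqref{eq:count} and the monotonicity of $\Nn_r$,
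\[
\frac{N_\Om(\sigma-2r)}w\le\Nn_r(0)\le\Nn_r(t)\le e^{4r}\Big(|\Om|-\frac34J\Big)+\frac J4\le e^{4r}\Big(|\Om|-\frac J2\Big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_exp}]
If $c_0n^{1/8}\ge1$, we take $L=\lfloor c_0n^{1/8}\rfloor$. Proposition \ref{prop_exp} and Lemma \ref{lem_reduction} give \eqref{eq:main} with the factor $\exp(12\cdot2^{-L})\le1+C\exp(-cn^{1/8})$, where $c=c_0\log2$. The remaining dimensions are covered by \eqref{eq:LY}.
\end{proof}

\section{Discussion and consequences}\label{sec:disc}

\subsection{Proof of Corollaries \ref{cor_polya} and \ref{cor_opt}}
\begin{proof}[Proof of Corollary \ref{cor_polya}]
Taking $\lb=\lb_k(\Om)$ in \eqref{eq:main}, we obtain
\begin{equation}\label{eq:atk}
1\le(1+\eps_n)\Big(\frac{\lb_k(\Om)}{\Lambda_k(\Om)}\Big)^{n/2}\Big(1-\frac1{2|\Om|}J_\Om\Big(\frac n{16\lb_k(\Om)}\Big)\Big),
\end{equation}
which contains the first inequality. Taking instead $\lb=\Lambda_k(\Om)$ and using Lemma \ref{lem_riesz},
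\[
N_\Om(\Lambda_k(\Om))\le(1+\eps_n)\,k\Big(1-\frac{k^{-1/n}}{64}\Big).
\]
If $k\le(64\eps_n)^{-n}$, the right-hand side is at most $(1-\eps_n^2)k<k$, so $\lb_k(\Om)>\Lambda_k(\Om)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_opt}]
The first assertion follows from Corollary \ref{cor_polya} and Weyl's law for $B$. The second follows from \eqref{eq:atk}, since $(1+\eps_n)^{-1}(1+\delta)^{-1}\ge1-\eps_n-\delta$.
\end{proof}

\subsection{The fractional Laplacian}
For $0<\alpha<1$, let $\lb_k^{(\alpha)}(\Om)$ be the eigenvalues of the form $\int|\xi|^{2\alpha}|\widehat u|^2$ on the closure of $C_c^\infty(\Om)$. The analogue of P\'olya's conjecture, $\lb_k^{(\alpha)}\ge\Lambda_k^\alpha$, is false in dimension one and, for most values of $\alpha$, in dimension two \cite{KLS19}. Our estimate nevertheless persists.

\begin{proposition}
For every $\alpha\in(0,1)$ there is $n_\alpha$ such that, for $n\ge n_\alpha$, Theorem \ref{main_exp} and Corollary \ref{cor_polya} hold with $\lb_k(\Om)$ replaced by $\lb_k^{(\alpha)}(\Om)^{1/\alpha}$, and with the same $\eps_n$.
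\end{proposition}
\begin{proof}
Apart from scaling and exhaustion, the operator enters only through \eqref{eq:count}, at the level $\lb=\sigma-2r\ge n/8$. For $n$ large we claim that
\[
e^{\lb-s}\ge1+\frac\lb\alpha\Big(1-\frac{s^\alpha}{\lb^\alpha}\Big)\qquad\text{for all }s\ge0.
\]
For $s\ge1$ this is a tangent line inequality for $y\mapsto\exp(-y^{1/\alpha})$, which is convex on $[1,\infty)$. For $s\le1$ it follows from $e^{\lb-1}\ge1+\lb/\alpha$. Hence $\|u\|=1$ and $\int|\xi|^{2\alpha}|\widehat u|^2\le\lb^\alpha$ imply $\langle u,P_1u\rangle\ge e^{-\lb}$, and \eqref{eq:count} follows as in Lemma \ref{lem_compare}.
\end{proof}

\subsection{About the remaining error}\label{ssec:limits}
The error $\eps_n$ comes from the width $2^{-L}$ of the smoothed step function. To remove it, one would have to take this width smaller than $J/|\Om|$, which can be arbitrarily small in a fixed dimension. Two things prevent this in our argument. Each of the $L$ dyadic windows contributes to \eqref{eq:master}, and we use no cancellation between them. Moreover, the remainder $Z$ of Lemma \ref{lem_split}, which is present for instance when $\Om$ has many tiny holes, is made small only at the price of the factor $L^2$. We do not expect the resulting exponent $1/8$ to be optimal.

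We have not tracked the absolute constants, and we claim no improvement of \eqref{eq:LY} in low dimension. In high dimension, a counterexample to \eqref{eq:polya}, if there is one, is very constrained. Its index must exceed $(64\eps_n)^{-n}$, it can violate the inequality by at most the factor $1+\eps_n$, and by Corollary \ref{cor_opt} it loses at most a fraction $2\eps_n$ of its heat by the time $n/(16\lb_k)$.

\end{document}
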